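\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\cX}{\mathcal X}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}\newcommand{\Iso}{\operatorname{Iso}}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

\title[Ergodic decomposition at a fixed mass]{Ergodic Decomposition at a Fixed Mass for the Derivative Nonlinear Schr\"odinger Equation}
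\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ergodic components of the Gibbs measure of the derivative nonlinear Schr\"odinger equation on $\T$, and of its conditioning on a fixed mass. For every $m>0$ and almost every datum chosen from the Wiener measure at mass $m$, we prove that the closure of the trajectory is a whole connected component of an isospectral set of the Kaup--Newell operator. This component is an infinite dimensional torus, and the trajectory is equidistributed in it. Hence the only measurable conserved quantities of the Gibbs dynamics are functions of the mass, the spectrum, the mean and one discrete label. The main steps are an Arnold--Liouville type theorem for a non-selfadjoint Lax operator below $H^{1/2}(\T)$ and a nondegeneracy theorem for its frequencies.
\end{abstract}

\maketitle

\section{Introduction}

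This paper concerns the long time statistics of the derivative nonlinear Schr\"odinger equation (DNLS) on $\T=\R/2\pi\Z$,
\begin{equation}\label{dnls}
iu_t+u_{xx}=i\partial_x(|u|^2u).
\end{equation}
We normalize $\int_\T 1\,dx=1$. The flow conserves the mean $\hat u(0)$ and the mass, momentum and energy
\begin{gather*}
m(u)=\int_\T|u|^2dx,\qquad P(u)=\int_\T\tfrac12|u|^4+i\bar u\,\partial_xu\,dx,\\
E(u)=\int_\T|\partial_xu|^2+\tfrac34 i\bar u^2\partial_x(u^2)+\tfrac12|u|^6dx .
\end{gather*}
The equation has the Hamiltonian form $u_t=\partial_x(\delta P/\delta\bar u)$.

The local theory is due to Herr \cite{H} and Gr\"unrock and Herr \cite{GH}. We use two global results. Bahouri and Perelman \cite{BP} proved global well-posedness in $H^1(\T)$, so smooth data of any size have global smooth solutions. Killip, Ntekoume and Vi\c san \cite{KNV} proved that the solution map extends to a continuous flow $\Phi_t$ on $\{u\in H^{1/6}(\T):m(u)<2\}$. In their normalization this mass bound reads $4\pi$.

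Gibbs measures for Schr\"odinger equations were introduced by Lebowitz, Rose and Speer \cite{LRS}, and shown to be invariant by Bourgain \cite{B}. For \eqref{dnls} the Gibbs measure $\rho$ is formally $e^{-E(u)-m(u)}du$, restricted to small mass. It was constructed by Thomann and Tzvetkov \cite{TT}. Its invariance was established in \cite{NORS}, \cite{NRSS}, and by a compactness method in \cite{BTT}.

Lebowitz, Rose and Speer asked how the phase space of such a system splits into invariant pieces. As a first step, Oh and Quastel \cite{OQ} conditioned the NLS measure on mass and momentum. With the same question in view, Brereton \cite{Br} constructed an invariant measure $\rho_m$ for \eqref{dnls} at each small mass $m$. The measures $\rho_m$ are not ergodic, since \eqref{dnls} has further conserved quantities. The problem is to find their ergodic components. This is what we do here.

For equations with a selfadjoint Lax operator the natural candidates are isospectral tori. See McKean and Trubowitz \cite{MT} for KdV, and McKean and Vaninsky \cite{MV} and Gr\'ebert and Kappeler \cite{GK} for the defocusing cubic NLS. The closest result without selfadjointness is the Arnold--Liouville theorem of Kappeler and Topalov \cite{KT} for the focusing cubic NLS. These works do not apply to \eqref{dnls}. Its Lax operator is focusing on one half of the real axis and defocusing on the other, and its gap lengths at the regularity of $\rho$ are not square summable. Moreover, a torus is an ergodic component only when its frequencies are rationally independent, and we need this on every level set of the mass.

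\subsection{The measures $\mu_m$ and the isospectral sets}
Let $\mu$ be the law of
\[
u(x)=\sum_{n\in\Z}\frac{g_n}{\langle n\rangle}e^{inx},
\]
where the $g_n$ are independent standard complex Gaussians. Let $\mu_m$ be $\mu$ conditioned on $m(u)=m$. Since $|g_0|^2$ is exponentially distributed, $\mu_m$ has an explicit description for every $m>0$. It is the law of
\begin{equation}\label{chart}
u=(m-m(u^\perp))^{1/2}e^{i\vartheta}+u^\perp ,
\end{equation}
where $\vartheta$ is uniform and independent of the mean zero part $u^\perp$, and $u^\perp$ has density proportional to $e^{m(u^\perp)}1_{m(u^\perp)<m}$ with respect to its law under $\mu$.

We have $\rho\ll\mu$ and $\rho_m\ll\mu_m$. By \cite{Br}, $\rho_m$ is the weak limit in $H^{1/6}$ of the normalized restrictions of $\rho$ to shrinking mass intervals. It is therefore invariant under the continuous flow $\Phi_t$.

\begin{definition}
For $u\in L^2(\T)$ and $z\in\C$, let $Y(x,z)$ solve the Kaup--Newell system \cite{KN}
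\begin{equation}\label{lax}
\partial_xY=UY,\qquad Y(0,z)=I,\qquad U=\begin{pmatrix}iz/2&u\\-z\bar u/2&-iz/2\end{pmatrix}.
\end{equation}
The discriminant is $\Delta_u(z)=\frac12\operatorname{tr}Y(2\pi,z)$, and the isospectral set is
\[
\Iso(u)=\{v\in L^2(\T):\ \Delta_v=\Delta_u,\ m(v)=m(u),\ \hat v(0)=\hat u(0)\}.
\]
We write $\cK(u)$ for the connected component of $\Iso(u)$ that contains $u$.
\end{definition}

Our first theorem has no restriction on the mass.

\begin{theorem}\label{A}
Let $m>0$. The following hold for $\mu_m$-almost every $u$.
\begin{enumerate}
\item The smooth solutions with data $P_{\le j}u$ converge in $C([-T,T];H^{1/6})$, for every $T$, to a global solution $u(t)$ of \eqref{dnls}.
\item The set $\cK(u)$ is compact in $H^{1/6}$. There is a homeomorphism from $\T^\infty$ onto $\cK(u)$ which carries a dense one-parameter subgroup to $t\mapsto u(t)$.
\item If $\sigma_u$ is the image of Haar measure, then every continuous $F:H^{1/6}\to\C$ satisfies
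\[
\lim_{T\to\infty}\frac1T\int_0^TF(u(t))\,dt=\int F\,d\sigma_u .
\]
\end{enumerate}
\end{theorem}

The second theorem answers the question of Lebowitz, Rose and Speer for \eqref{dnls}.

\begin{theorem}\label{Bthm}
Let $\nu$ be $\rho$ or $\rho_m$. More generally, let $\nu$ be any $\Phi_t$-invariant probability measure on $\{m(u)<2\}$ that is absolutely continuous with respect to $\mu$ or to some $\mu_m$. Then
\[
\nu=\int\sigma_u\,d\nu(u)
\]
is the ergodic decomposition of $\nu$. A measurable function is conserved if and only if it agrees $\nu$-almost everywhere with a function of $\cK(u)$. Each isospectral set contains at most countably many of these components. The components have pure point spectrum, and $\nu$ has entropy zero.
\end{theorem}

We do not compute the number of components of an isospectral set.

Section 2 outlines the proof. Section 3 studies the monodromy matrix of \eqref{lax}, and Section 4 defines the frequencies. In Section 5 we construct an action of $\T^\infty$ which contains the DNLS flow, and in Section 6 we show that its orbits are the sets $\cK(u)$. Section 7 proves that the frequencies are nondegenerate. The two theorems are proved in Section 8.

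\subsection{Notation}
We write $P_{\le j}$ for the projection onto the frequencies $|n|\le j$, and $\T^\infty$ for a product of circles indexed by $\Z\setminus\{0\}$. A prime denotes $\partial_z$, and $f^*(z)=\overline{f(\bar z)}$. The letter $\mathsf E$ denotes the matrix $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Set
\[
\langle z\rangle=(1+|z|^2)^{1/2},\qquad \eps(z)=\langle z\rangle^{-0.21},\qquad \eps_n=\eps(n).
\]
Let $\cX$ be the separable Banach space of $u$ with $\langle n\rangle^{0.99}\hat u(n)\to0$, under the corresponding supremum norm. We often use the bound
\begin{equation}\label{sum}
\sum_{k\in\Z}\frac{\langle k\rangle^{-a}}{\langle z-k\rangle}\lesssim\langle z\rangle^{-a}\log(2+|z|),\qquad 0<a<1 .
\end{equation}

\section{An overview of the argument}

When $u=0$ the function $\Delta^2-1=-\sin^2\pi z$ has a double zero at each integer. For small $u$ the $n$th Fourier mode splits the zero at $n\ne0$ by about $\pm\sqrt{-2n}\,|\hat u(n)|$. The splitting is real for $n<0$ and imaginary for $n>0$, and under $\mu$ it has size $|n|^{-1/2}$. For a general $u$ we group the zeros in pairs and surround each pair by a contour.

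Integrating the Hamiltonian vector field of $\Delta(z)$ over such a contour, with a suitable weight, gives a $2\pi$-periodic flow. These contour integrals go back to Flaschka and McLaughlin \cite{FM}, and our proof of periodicity uses the factorization method of Reyman and Semenov-Tian-Shansky \cite{RS}. The periodic flows generate an action of $\T^\infty$. We locate the DNLS flow inside this action by approximating it with commuting flows, as in \cite{KNV}. Its frequencies $\omega_n$ come from a linear problem which replaces the normalized differentials of \cite{KLT}.

It remains to exclude the relations $\sum k_n\omega_n=0$. We differentiate such a relation in $u$ and pair it with a holomorphic differential $\Omega\,dz$ that has periods $2\pi i k_n$. This device is familiar from nondegeneracy theorems for finite gap solutions \cite{BK}. Here it forces $\Omega\,dz$ to be a rational multiple of the differential of the quasimomentum. But a nonconstant rational multiple has a nonzero period around every distant open gap. Almost surely all gaps are open, whereas only finitely many $k_n$ are nonzero. This contradiction needs no perturbation theory, which is why the mass can be arbitrary.

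\section{The monodromy matrix}

\subsection{Commuting vector fields}
Write the monodromy based at $x$ as
\[
M(x,z)=Y(x+2\pi,z)Y(x,z)^{-1}=\Delta(z)I+A(x,z),\qquad A=\begin{pmatrix}D&B\\C&-D\end{pmatrix}.
\]
It is entire in $z$ and periodic in $x$. The equation $\partial_xA=[U,A]$ reads
\begin{equation}\label{ode}
\partial_xD=uC+\tfrac z2\bar uB,\qquad \partial_xB=izB-2uD,\qquad \partial_xC=-izC-z\bar uD .
\end{equation}
Conjugation by $\left(\begin{smallmatrix}0&1\\-z/2&0\end{smallmatrix}\right)$ applies $*$ to each entry of $U$. Together with $\det M=1$ this gives
\begin{equation}\label{det}
\Delta^*=\Delta,\qquad D^*=-D,\qquad C=-\tfrac z2B^*,\qquad \Delta^2-1=D^2-\tfrac z2BB^* .
\end{equation}
At $z=0$ we have $\Delta=1$ and $A=2\pi\hat u(0)\mathsf E$. Variation of constants gives
\begin{equation}\label{var}
\delta M(0,z)=M(0,z)\int_0^{2\pi}Y^{-1}\delta U\,Y\,dx,\qquad
\delta\Delta(z)=-\frac{\pi z}2\int_\T B^*\delta u+B\,\delta\bar u\,dx .
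\end{equation}

For $w\in\C$, let $X_w$ be the complex vector field $\delta u=\partial_xB(\cdot,w)$, $\delta\bar u=\partial_xB^*(\cdot,w)$. By \eqref{var} it is the Hamiltonian field of $-2(\Delta(w)-1)/\pi w$. It vanishes when $w=0$.

\begin{lemma}\label{fields}
We have
\begin{equation}\label{laxt}
X_wM(x,z)=[V_w(x,z),M(x,z)],\qquad V_w(x,z)=\frac z{w-z}A(x,w)+B(x,w)\mathsf E .
\end{equation}
The fields $X_w$ commute. They annihilate $\Delta(z)$, $\hat u(0)$, $m$ and, at smooth $u$, also $P$.
\end{lemma}

\begin{proof}
Substituting \eqref{ode} at $w$ gives $X_wU=\partial_xV_w-[U,V_w]$, which implies \eqref{laxt}. Taking the trace gives $X_w\Delta(z)=0$. So the Hamiltonians Poisson commute, and hence the fields commute. The mean is clearly preserved. By \eqref{ode} and \eqref{det},
\[
\bar u\,\partial_xB+u\,\partial_xB^*=2i\partial_xD .
\]
Therefore $X_wm=0$, and
$X_wP=\int_\T 2i\partial_x(|u|^2D)+w(B^*\partial_xu+B\,\partial_x\bar u)\,dx=0$.
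\end{proof}

In particular, smooth solutions of \eqref{dnls} conserve $\Delta$. By \eqref{ode}, $X_w$ is smooth on $L^2$ and bounded on bounded sets, and $\|X_w(u)\|_{H^k}\le C(\|u\|_{H^{k-1}})(1+\|u\|_{H^k})$. Consequently any real superposition of the $X_w$, over a compact set of $w$, has a global flow on $L^2$. This flow preserves smoothness and commutes with \eqref{dnls} on smooth functions.

\subsection{Bounds for large $z$}

\begin{lemma}\label{crude}
If $u\in L^2$, then $|M(0,z)|\lesssim e^{\pi|\Im z|+C|z|^{1/2}}$, and $|B(0,\pm i\kappa)|\lesssim\kappa^{-1/2}e^{\pi\kappa}$ for $\kappa\ge1$.
\end{lemma}

\begin{proof}
For the first bound, conjugate \eqref{lax} by $\operatorname{diag}(1,\sqrt z)$ and apply Gronwall's inequality. For the second, write the second column of $Y$ as $e^{\kappa x/2}(f,h)$, so that $(f,h)=(0,1)$ at $x=0$. At $z=i\kappa$ we have $\partial_xf=-\kappa f+uh$ and $\partial_xh=-\frac{i\kappa}2\bar uf$. At $z=-i\kappa$ we have $\partial_xf=uh$ and $\partial_xh=-\kappa h+\frac{i\kappa}2\bar uf$. In each case eliminate the damped component. Since
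\[
\kappa\iint_{0<s<x<2\pi}e^{-\kappa(x-s)}|u(x)u(s)|\,ds\,dx\lesssim\|u\|_{L^2}^2,
\]
Gronwall's inequality and Cauchy--Schwarz give $|f|\lesssim\kappa^{-1/2}$.
\end{proof}

To obtain analytic dependence on $u$, in the next statement we replace $\bar u$ by an independent function $\tilde u$ and put $m=\int_\T u\tilde u\,dx$.

\begin{proposition}\label{asym}
Uniformly for $(u,\tilde u)$ in a bounded subset of $\cX\times\cX$, the diagonal entries of $M(0,z)$ are
\[
e^{\pm i\pi(z+m)}+O\big(\langle z\rangle^{-0.45}e^{\pi|\Im z|}\big).
\]
\end{proposition}

\begin{proof}
By the first bound of Lemma \ref{crude} and the Phragm\'en--Lindel\"of theorem, we may assume that $z$ is real and large. Let $\lambda^2=z/2$ and
\[
a=\lambda\int_0^xue^{-izs}ds,\qquad \tilde a=-\lambda\int_0^x\tilde ue^{izs}ds,\qquad
\Lambda=\begin{pmatrix}0&a\\\tilde a&0\end{pmatrix},\qquad H=\int_0^x\tilde a\,\partial_sa\,ds .
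\]
By \eqref{sum}, $|\Lambda|\lesssim|z|^{-0.49}\log|z|$ on $[0,2\pi]$. We claim that
\begin{equation}\label{Hest}
H(x)=\frac i2\int_0^xu\tilde u\,ds+O(|z|^{-0.98}\log^2|z|).
\end{equation}
Expand $u=\sum u_ke^{ikx}$ and $\tilde u=\sum\tilde u_le^{-ilx}$. Then $H=\sum u_k\tilde u_lI_{kl}$, where
\[
I_{kl}=\frac{iz}{2(z-l)}\int_0^xe^{i(k-l)s}-e^{i(k-z)s}ds
=O\Big(\frac{|z|}{\langle z-l\rangle}\Big(\frac1{\langle k-l\rangle}+\frac1{\langle k-z\rangle}\Big)\Big).
\]
Summing first in $k$ by \eqref{sum}, we find that the terms with $|l|>|z|/2$ are within the stated error, both in $H$ and in $\int_0^xu\tilde u$. For $|l|\le|z|/2$ the same is true of the second exponential, and of the change made by replacing $z/(z-l)=1+O(|l/z|)$ by $1$. This proves \eqref{Hest}.

Remove the factors $e^{\pm izx/2}$ from \eqref{lax} and conjugate by $\operatorname{diag}(1,\lambda)$. The system becomes $\partial_xW=(\partial_x\Lambda)W$. If $W=(I+\Lambda)Z$, then
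\[
\partial_xZ=(I+\Lambda)^{-1}(\partial_x\Lambda)\Lambda Z .
\]
The diagonal matrix $(\partial_x\Lambda)\Lambda$ has the bounded primitive $\operatorname{diag}(H,a\tilde a-H)$. The rest of the coefficient has $L^1$ norm $\lesssim|z|^{1/2}\|\Lambda\|_{L^\infty}^2\lesssim|z|^{-0.45}$. Hence $W=\operatorname{diag}(e^H,e^{-H})+O(|z|^{-0.45})$, and we set $x=2\pi$.
\end{proof}

Rouch\'e's theorem now locates the zeros of $\Delta^2-1$. If $N$ is large, there are $4N+2$ of them in $|z+m|<N+\frac12$. For each $|n|>N$ there are two within $O(|n|^{-0.225})$ of $n-m$, and there are no others.

\subsection{Simplicity of the spectrum}
Let $\cS_m=\{u\in\cX:m(u)=m,\ \hat u(0)\ne0\}$. It is a real analytic manifold with the coordinates \eqref{chart}.

\begin{lemma}\label{null}
We have $\mu_m(\cS_m\setminus H^{1/2})=1$, and every nonempty open subset of $\cS_m$ has positive measure. If a real analytic function on an open subset of $\cS_m$ has a zero set with empty interior, then this zero set is $\mu_m$-null.
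\end{lemma}

\begin{proof}
The first two statements follow from \eqref{chart} and the corresponding facts for Gaussian series. For the last, note that trigonometric polynomials are dense in $\cX$. So at each zero, some partial derivative of finite order in the coordinates $\vartheta,\Re\hat u(n),\Im\hat u(n)$ is nonzero. The zero set is thus covered by countably many sets $\{g=0,\ \partial_jg\ne0\}$. Such a set meets every line in the $j$th coordinate direction in a countable set, so it is null by Fubini's theorem.
\end{proof}

We call $u$ \emph{simple} if all zeros of $\Delta_u^2-1$ are simple. In that case $A(x,z)$ never vanishes, because $\det A=1-\Delta^2$. Hence a holomorphic traceless matrix that commutes with $A$ has the form $\alpha A$ with $\alpha$ holomorphic.

\begin{proposition}\label{simple}
For each $m>0$, $\mu_m$-almost every $u$ is simple.
\end{proposition}

\begin{proof}
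On a ball in $\cS_m$, and for each large $N$, the discriminant of the $4N+2$ zeros in $|z+m|<N+\frac12$ is analytic in $u$. By Lemma \ref{null} it suffices to show that it does not vanish on an open set. Suppose that it does. Near a point of this set where the number of distinct zeros is largest, there is a multiple zero $\zeta(u)$ that depends analytically on $u$. It is not $0$, since $\Delta^2-1=-2\pi^2|\hat u(0)|^2z+O(z^2)$.

Differentiate $\Delta(\zeta(u))=\pm1$ along $\cS_m$ and use $\Delta'(\zeta)=0$. By \eqref{var}, $B(\cdot,\zeta)=cu$ and $B^*(\cdot,\zeta)=c\bar u$ for a constant $c$. As $B,B^*\in H^1$, we have $c=0$ whenever $u\notin H^1$. By density and \eqref{det}, $M(0,\zeta(u))=\pm I$ throughout the open set. So the differential of $u\mapsto M(0,z)$ at $z=\zeta$ has complex rank at most one on the tangent space of $\cS_m$. On all pairs $(\delta u,\delta\bar u)$ it then has rank at most two.

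However, its rank is three. Indeed, suppose that a traceless matrix $A_0$ satisfies $\operatorname{tr}(A_0\delta M)=0$ for all variations. By \eqref{var}, $YA_0Y^{-1}$ is diagonal for all $x$. It is then constant and commutes with $U$, which forces $A_0=0$.
\end{proof}

\section{A linear problem on the spectral curve}

\subsection{Contours and the quasimomentum}
Fix a simple $u_*\in\cX$ with mass $m_*$, and a large $N$. For $|n|>N$ let $\cD_n$ be the disc $|z+m_*-n|<\frac14$. By \eqref{det} we have $\Delta^2\le1$ for $z\ge0$, so there are no positive zeros. We pair the remaining $4N+2$ zeros as follows. The real ones are paired consecutively and joined by segments. Each nonreal one is joined to its conjugate by a symmetric arc that crosses the positive axis, the arcs being disjoint. Thicken these segments and arcs to smooth symmetric Jordan domains $\cD_n$, $|n|\le N$, with disjoint closures in $|z+m_*|<N+\frac12$. Label them so that $0\in\cD_0$. Set
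\[
\Gamma_n=\partial\cD_n,\qquad \cE=\C\setminus\bigcup_n\cD_n .
\]

Let $\cU$ be a small neighborhood of $u_*$ in $\cX$. In Sections 4 to 7 we take $u\in\cU$ and write $m=m(u)$. Each $\cD_n$ contains two zeros $\zeta_n^\pm$, which may coincide if $|n|>N$. We join them by a cut in $\cD_n$. Off this cut define $r_n=((z-\zeta_n^+)(z-\zeta_n^-))^{1/2}$, with $r_n\sim z$ at infinity. Off all the cuts define $y=(\Delta^2-1)^{1/2}$, with
\[
y=i\sin\pi(z+m)\,(1+O(\eps(z)^2))\qquad\text{as }z\to\infty\text{ in }\cE .
\]
Then $y^*=-y$ on $\cE$, and $y/r_n$ is holomorphic and nonvanishing in $\cD_n$.

The estimates of Sections 4 and 5 are uniform in $u\in\cU$. Those stated on $\cE$ also hold on a collar of fixed width inside the contours. We may therefore move a contour inward when estimating a Cauchy integral. A \emph{large circle} means a circle $|z+m|=R$ with $R\in\Z+\frac12$ large.

\begin{definition}
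A function $F$, holomorphic near every $\Gamma_n$, is admissible with constants $\theta_n$ if $(F-\theta_n)/y$ extends holomorphically to $\cD_n$ for every $n\in\Z$.
\end{definition}

\begin{lemma}
There is a holomorphic function $p$ on $\cE$ with
\begin{equation}\label{p}
e^{i\pi p}=\Delta+y,\qquad p'=\frac{\Delta'}{i\pi y},\qquad p=z+m+O(\eps(z)^2).
\end{equation}
It is admissible with integer constants $p_n$, and $p_n=n$ for large $|n|$.
\end{lemma}

\begin{proof}
The period $\oint_{\Gamma_n}p'dz$ is an even integer, because $\Delta+y$ is single valued. It is also purely imaginary, because $(p')^*=p'$ and $\Gamma_n$ is symmetric. So it vanishes. The asymptotics follow from Proposition \ref{asym} and $(\Delta+y)(\Delta-y)=1$. The function $p'$ takes opposite values on the two sides of a cut. Hence $p$ takes the same integer value $p_n$ at both endpoints, and $(p-p_n)/y$ is bounded and has no jump. Finally $p_n=\frac1{2\pi i}\oint_{\Gamma_n}p\,r_n^{-1}dz=n+o(1)$.
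\end{proof}

\subsection{Solution of the linear problem}

\begin{proposition}\label{lin}
\begin{enumerate}
\item If $F$ is holomorphic on $\cE$, admissible and $O(\eps(z))$, then $F$ and its constants vanish.
\item Let $g_n$ be holomorphic on $\cD_n$ and uniformly bounded. There are a unique holomorphic $G=O(\eps(z))$ on $\cE$ and bounded constants $\theta_n$ such that each $(G+g_n-\theta_n)/y$ extends holomorphically to $\cD_n$.
\item The solution operator depends analytically on $u$. If a bounded family of data converges uniformly on each $\cD_n$, then each $\theta_n$ converges. If $g_n'=O(\langle n\rangle^{-2})$, then $G'=O(\langle z\rangle^{-2})$ on $\cE$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The function $F$ continues to the complement of the cuts, and $F-\theta_n$ takes opposite values on the two sides of the $n$th cut. Apply $2i\iint|F'|^2=\oint\bar F\,dF$ inside a large circle. A cut contributes nothing, since $\oint dF=0$ and the two sides cancel in $\oint\overline{(F-\theta_n)}\,dF$. On the circle, Cauchy's estimate gives $|F'|\lesssim\eps(R)/\langle\Im z\rangle$. So the circle contributes $O(\eps(R)^2\log R)$, and $F'=0$.

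(2) For $g$ bounded and holomorphic on $\cD_n$, and $z\notin\cD_n$, put
\[
\ell_ng=\frac1{2\pi i}\oint\frac{g\,dw}{r_n},\qquad
L_ng(z)=\ell_ng+\frac{r_n(z)}{2\pi i}\oint\frac{g(w)\,dw}{r_n(w)(w-z)} ,
\]
where the contour lies slightly inside $\Gamma_n$. Then $L_ng$ vanishes at infinity, $L_n1=0$, and $(L_ng+g-\ell_ng)/r_n$ extends holomorphically to $\cD_n$. Each $L_n$ is compact in the supremum norms, by Montel's theorem. It would be zero if $r_n$ were linear. For $|n|>N$, $r_n$ is a linear function times $1+O(\eps_n^2)$ on and outside the contour. Thus $\|L_n\|\lesssim\eps_n^2$.

We seek $G=\sum G_n$, where $G_n$ is holomorphic off $\cD_n$ and vanishes at infinity, and we use the norm $\sup_n\|G_n\|_\infty/\eps_n$. It is enough to solve
\begin{equation}\label{system}
G_n=L_n\Big(g_n+\sum_{k\ne n}G_k\Big),\qquad n\in\Z,
\end{equation}
and to let $\theta_n$ be $\ell_n$ of the same argument. On $\cD_n$ we have $|G_k|\lesssim\|G_k\|_\infty/\langle n-k\rangle$. So by \eqref{sum} the right side of \eqref{system} is $O(\eps_n^2)$. It follows that the system is a compact perturbation of the identity, and that $G=O(\eps(z))$ for any solution. Its kernel is trivial by (1). The Fredholm alternative gives a solution.

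(3) The operators $L_n$ extend holomorphically to pairs $(u,\tilde u)$ near $(u,\bar u)$, with the same bounds. This gives the first claim. The second follows from $\|L_n\|\lesssim\eps_n^2$. For the third, $L_n1=0$ gives
\[
\|G_n\|_\infty\lesssim\eps_n^2\Big(\langle n\rangle^{-2}+\sum_{k\ne n}\frac{\|G_k\|_\infty}{\langle n-k\rangle^2}\Big).
\]
After finitely many iterations $\|G_n\|_\infty\lesssim\langle n\rangle^{-2}$, and the bound on $G'$ follows.
\end{proof}

By uniqueness, the $\theta_n$ are real when $g_n^*=g_n$ for all $n$.

\begin{definition}
Apply Proposition \ref{lin} to $g_n=(p-p_n)^2$, and write the result as
\begin{equation}\label{G}
G+(p-p_n)^2-\eta_n=yR_n,\qquad R_n\text{ holomorphic in }\cD_n .
\end{equation}
The frequencies are
\begin{equation}\label{omega}
\omega_n=2m(p_n-p_0)-(p_n^2-p_0^2)-(\eta_n-\eta_0),\qquad n\ne0 .
\end{equation}
\end{definition}

The periods of $p$ and the constants $p_n$ are integers, so they do not change under small complex perturbations of $(u,\bar u)$. Therefore $\eta_n$ and $\omega_n$ are real analytic on $\cU$.

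\section{Construction of the torus action}

\subsection{Bounds on the isospectral set}
A point of $\Iso(u)$ is only known to lie in $L^2$, so Proposition \ref{asym} does not apply to it. We recover the bounds that we need from $\Delta$. On the real axis \eqref{det} reads
\begin{equation}\label{real}
1-\Delta^2=|D|^2+\tfrac z2|B|^2 .
\end{equation}
Thus $|D|\ge\frac12$ at the points $z=n-m+\frac12$, $n<-N$, for every $v\in\Iso(u)$.

\begin{definition}
Let $\cI$ be the set of $v\in\Iso(u)$ for which $D_v(0,z)/(i\sin\pi(z+m))$ is positive at all of these points.
\end{definition}

The set $\cI$ is closed, and it contains $u$ by Proposition \ref{asym}. Each sign condition is open and closed in $\Iso(u)$, so $\cI$ is a union of connected components of $\Iso(u)$. In particular it is preserved by translations and by the flows of Section 3. Put $S=A/y$, so that $S^2=I$.

\begin{proposition}\label{bounds}
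Uniformly for $v\in\cI$, $x\in\T$ and $z\in\cE$,
\begin{equation}\label{S}
S_{11}=1+O(\eps(z)^2),\qquad S_{12}=O(\langle z\rangle^{-1/2}\eps(z)).
\end{equation}
The set $\cI$ is bounded in $H^{1/5}$, and hence compact in $H^{1/6}$ and in $L^3$.
\end{proposition}

\begin{proof}
By translation we may take $x=0$. For $n\ge-N$ let $\xi_n=n-m$. For $n<-N$ the sign condition gives a real zero $\xi_n$ of $D$ within $\frac12$ of $n-m$, and $\Delta(\xi_n)^2\ge1$ by \eqref{real}. In both cases \eqref{real} and Proposition \ref{asym} give
\[
\xi_n=n-m+O(\langle n\rangle^{-0.225}),\qquad |B(\xi_n)|\lesssim\langle n\rangle^{-0.725},
\]
the indices $|n|\le N$ being controlled by the mass. Let
\[
\chi(z)=\sin\pi(z+m)\prod_{n<-N}\frac{z-\xi_n}{z+m-n}.
\]
By \eqref{sum}, $|\chi|\asymp e^{\pi|\Im z|}$ when $\operatorname{dist}(z+m,\Z)\ge\frac18$, and $|\chi'(\xi_n)|\asymp1$. By Lemma \ref{crude}, the entire function
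\[
\frac{B(z)}{\chi(z)}-\sum_n\frac{B(\xi_n)}{\chi'(\xi_n)(z-\xi_n)}
\]
has order at most $\frac12$ and tends to zero along the imaginary axis. It vanishes by the Phragm\'en--Lindel\"of theorem. Now \eqref{sum} and the maximum principle give
\begin{equation}\label{Bbound}
|B(z)|\lesssim\langle z\rangle^{-1/2}\eps(z)e^{\pi|\Im z|},\qquad z\in\C .
\end{equation}
By \eqref{det}, $S_{11}^2=1+O(\eps(z)^2)$. The sign condition selects the root, and \eqref{S} follows.

Next take $z=i\kappa$ with $\kappa$ large, and let $a=-S_{12}/(1+S_{11})$. The vector $(a,1)$ spans the eigenspace of $M(x,z)$ with eigenvalue $e^{-i\pi p}$. So \eqref{lax} gives
\[
\partial_xa=iza+v+\tfrac z2\bar va^2,\qquad p\equiv z-iz\int_\T\bar va\,dx\pmod2 .
\]
We have $|za^2|\lesssim\eps(\kappa)^2$, and $(\partial_x+\kappa)^{-1}$ has norm at most $1/\kappa$ on $L^2$. Hence
\[
p-z\equiv\sum_k\frac{z|\hat v(k)|^2}{z-k}+O(\eps(\kappa)^2)\pmod 2 .
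\]
Take real parts and use \eqref{p}. The quantity $\sum_k\frac{k^2}{\kappa^2+k^2}|\hat v(k)|^2$ is then within $O(\kappa^{-0.42})$ of $2\Z$. It is continuous in $\kappa$ and tends to zero, so it is $O(\kappa^{-0.42})$. This bounds the $H^{1/5}$ norm.
\end{proof}

\subsection{Periodic flows}
For $n\ne0$ define
\[
\mathbf X_n=\frac1{4\pi}\oint_{\Gamma_n}X_w\frac{dw}{w\,y(w)},\qquad
\mathbf V_n(z)=\frac1{4\pi}\oint_{\Gamma_n}V_w(z)\frac{dw}{w\,y(w)} .
\]
Here $y$ is the fixed function attached to $u$. The field $\mathbf X_n$ is real, because $\Gamma_n$ is symmetric and $y^*=-y$. By \eqref{laxt}, $\mathbf X_nA=[\mathbf V_n,A]$, and
\[
\mathbf V_n(z)=\frac1{4\pi}\oint_{\Gamma_n}\Big(\frac1{w-z}-\frac1w\Big)S(w)+\frac{S_{12}(w)}w\mathsf E\ dw .
\]
Thus $\mathbf V_n(0)$ is a multiple of $\mathsf E$, $\mathbf V_n(\infty)$ is lower triangular, and the boundary values on $\Gamma_n$ satisfy
\begin{equation}\label{jump}
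\mathbf V_n^{\rm in}-\mathbf V_n^{\rm out}=\tfrac i2S .
\end{equation}
If $z\in\cE$, or if $z$ keeps a fixed distance from $\Gamma_n$, then \eqref{S} gives
\begin{equation}\label{Vest}
(\mathbf V_n)_{11}=\tfrac i21_{\cD_n}(z)+c_n+O\Big(\frac{\eps_n^2}{\langle z-n\rangle}\Big),\qquad
(\mathbf V_n)_{12}=O\Big(\frac{\eps_n|n|^{-1/2}}{\langle z-n\rangle}\Big),
\end{equation}
where $c_n=O(\eps_n^2/|n|)$ does not depend on $z$.

\begin{proposition}\label{action}
The flow of each $\mathbf X_n$ on $\cI$ is $2\pi$-periodic. These flows generate a continuous action $\Theta$ of $\T^\infty$ on $\cI$.
\end{proposition}

\begin{proof}
Fix $x$. Along a trajectory, solve $\partial_tg=\mathbf V_ng$, $g(0)=I$, separately inside and outside $\Gamma_n$. On both sides $A(t)=gA(0)g^{-1}$. So by \eqref{jump}, the matrix $(g^{\rm out})^{-1}g^{\rm in}$ on $\Gamma_n$ solves a linear equation in $t$ with the constant coefficient $\frac i2S(0)$. It equals $e^{itS(0)/2}$, which is $-I$ at $t=2\pi$. At that time $g^{\rm out}$ extends to a bounded entire function. It is upper unipotent at $0$ and lower triangular at $\infty$, so it is $I$. Hence $A(x,z)$ returns to its initial value for all $x$ and $z$. By the second equation of \eqref{ode}, so does $v$.

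The flows commute, and $\|\mathbf X_n\|_{H^{-1}}\lesssim|n|^{-3/2}$ on $\cI$ by \eqref{S}. Their infinite composition therefore converges uniformly in $H^{-1}$. On the compact set $\cI$ this topology agrees with that of $H^{1/6}$.
\end{proof}

\subsection{The DNLS flow}

\begin{proposition}\label{flow}
For $v\in\cI$ we have $\Theta(t(p_n-p_0)_n)v=v(\cdot+t)$, and $\Theta(t\omega)v$ solves \eqref{dnls} in the sense of distributions. The smooth solutions with data $P_{\le j}u$ converge to $\Theta(t\omega)u$ in $C([-T,T];H^{1/6})$ for every $T$.
\end{proposition}

\begin{proof}
Let $w=\pm i\kappa+O(1)$ and $\kappa\to\infty$. All limits below are uniform on $\cI$. By \eqref{ode}, $\frac{iw}2S_{12}=-iw(\partial_x-iw)^{-1}(vS_{11})$. This tends to $v$ in $L^3$ by Proposition \ref{bounds}. Then \eqref{det} gives $w(S_{11}-1)\to-|v|^2$ in $L^{3/2}$. Using \eqref{ode} again, we find in $H^{-2}$ that
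\begin{equation}\label{exp}
\frac i2S_{12}=\frac{vS_{11}}w+\frac{\partial_xS_{12}}{2w}=\frac vw-\frac{\mathcal N(v)+o(1)}{w^2},\qquad \mathcal N(v)=|v|^2v+i\partial_xv .
\end{equation}

For real $a,b$ let $h(s)=\kappa^2(as^2+bs)/(s^2+\kappa^2)$. The functions
\[
g_n=\tfrac12\big(h(p)+h(2p_n-p)\big)-h(p_n)
\]
are holomorphic in $\cD_n$ and bounded uniformly in $n$ and $\kappa$. They tend to $a(p-p_n)^2$. Let $G^\kappa$ be given by Proposition \ref{lin} for these data. Then $F=h(p)+G^\kappa$ is admissible. Its constants $\theta_n^\kappa$ are real and bounded in $n$, and
\[
\theta_n^\kappa\to a(p_n^2+\eta_n)+bp_n\qquad\text{as }\kappa\to\infty .
\]
In $\cE$, $F$ is bounded at infinity and has two simple poles, at the points $w_\pm$ where $p$ equals $s_\pm=\pm i\kappa$. By \eqref{p} and Cauchy's estimate, $w_\pm=s_\pm-m+o(1)$ and $p'(w_\pm)=1+o(\kappa^{-1})$.

Integrate $(F-\theta_0^\kappa)X_w/(4\pi wy)$ over a large circle. The integral tends to zero in $H^{-1}$ by \eqref{S}. On $\Gamma_n$ we may replace $F$ by $\theta_n^\kappa$. This is also true for $n=0$, because $X_w$ vanishes at $w=0$. The residue theorem and \eqref{exp} give
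\begin{align*}
\sum_{n\ne0}(\theta_n^\kappa-\theta_0^\kappa)\mathbf X_n
&=\sum_\pm\frac{s_\pm^2(as_\pm+b)}2\cdot\frac{i\,\partial_xS_{12}(w_\pm)}{2w_\pm p'(w_\pm)}\\
&=\partial_x\big(bv+a(2mv-\mathcal N(v))\big)+o(1)
\end{align*}
in $H^{-3}$. Call this field $X^\kappa$. It is a real combination of $X_{w_+}$ and $X_{w_-}$, and its flow on $\cI$ is $\Psi^\kappa_t=\Theta(t(\theta_n^\kappa-\theta_0^\kappa)_n)$. Letting $\kappa\to\infty$ with $(a,b)=(0,1)$ and with $(a,b)=(-1,2m)$ proves the first two assertions.

Keep $(a,b)=(-1,2m)$, and suppose first that $u$ is smooth. Its smooth solution $u(t)$ stays in $\cI$. Since the two flows commute, $\Psi^\kappa_{-t}u(t)$ has velocity $\partial_x\mathcal N-X^\kappa=o(1)$. Hence $u(t)=\Theta(t\omega)u$.

For general $u$, apply this to $P_{\le j}u$, which lies in $\cU$ for large $j$. Each $\omega_n$ and each $\mathbf X_n$ depends continuously on the base point in $\cU$, and the bound $\|\mathbf X_n\|_{H^{-1}}\lesssim|n|^{-3/2}$ is uniform. So the solutions converge in $C([-T,T];H^{-1})$. The uniform $H^{1/5}$ bound improves this to $H^{1/6}$.
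\end{proof}

\section{The isospectral tori}

In this section $u$ is simple, and monodromies are based at $x=0$ unless stated otherwise. Our aim is the following theorem.

\begin{theorem}\label{tori}
The set $\cI$ is a finite union of orbits of $\Theta$, and every stabilizer is finite. In particular, $\cK(u)$ is the orbit of $u$.
\end{theorem}

\subsection{Local coordinates}
Fix $v_0\in\cI$ and a large $N_1\ge N$. By \eqref{S}, $D_{v_0}$ has exactly one zero $\xi_n$ in $\cD_n$ for each $|n|>N_1$, and this zero is real. It has $2N_1+1$ other zeros, one of which is $0$. Let $z\,d(z)$ be the monic real polynomial with these other zeros.

For $|n|>N_1$, let $\tau_n$ be the zero of $\Delta'$ in $\cD_n$, which is real. Put $\gamma_n=|\Delta(\tau_n)^2-1|^{1/2}$. This is positive because $u$ is simple. We claim that, uniformly for $v\in\cI$,
\begin{equation}\label{rel}
|D_v(\xi_n)|\lesssim\eps_n\gamma_n,\qquad |n|^{1/2}|B_v(\xi_n)|\asymp\gamma_n .
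\end{equation}
Near $n-m$ we have $|D_v'|\asymp1$ and $|n|^{1/2}|B_v'|\lesssim\eps_n$, by \eqref{S} and Cauchy's estimate. Differentiating \eqref{det} at $\tau_n$ gives $|D_v(\tau_n)|\lesssim\eps_n|n|^{1/2}|B_v(\tau_n)|$. With \eqref{det} itself, this proves \eqref{rel} at $\tau_n$ in place of $\xi_n$. Taking $v=v_0$ gives $|\xi_n-\tau_n|\lesssim\eps_n\gamma_n$, and \eqref{rel} follows. We may therefore define
\[
\phi_n(v)=\arg B_v(\xi_n)\in\T,\qquad |n|>N_1 .
\]

For the remaining coordinates, let $b(v)$ be the class of $(B_v-B_{v_0})/z$ in $\C[z]/(d)$. Consider the real linear map
\[
\mathcal Lb=B_{v_0}^*b+B_{v_0}b^*,\qquad \mathcal L:\C[z]/(d)\to\R[z]/(d).
\]
Since $A_{v_0}$ never vanishes, $B_{v_0}$, $B_{v_0}^*$ and $d$ have no common zero. So each real class can be written as $B_{v_0}^*b_1+B_{v_0}b_2$, and it then equals $\mathcal L(\frac12(b_1+b_2^*))$. Thus $\mathcal L$ is onto, and its kernel has real dimension $2N_1$. Choose $2N_1$ real linear functionals that are coordinates on this kernel. Let $\phi_n(v)$, $0<|n|\le N_1$, be their values at $b(v)$.

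\begin{lemma}\label{inj}
The map $\phi=(\phi_n)_{n\ne0}$ is injective on a neighborhood of $v_0$ in $\cI$.
\end{lemma}

\begin{proof}
Suppose that $\phi(v_1)=\phi(v_2)$. Let $\delta$ denote the difference of a quantity at $v_1$ and $v_2$, and set
\[
\beta=|\delta b|+\sup_{|n|>N_1}|n|^{1/2}|\delta B(\xi_n)| .
\]
By \eqref{Bbound}, $\delta B/D_{v_0}$ tends to zero on large circles, so it is the sum of its principal parts. This gives $|\delta B|\lesssim\beta\langle z\rangle^{-1/2}\log(2+|z|)e^{\pi|\Im z|}$. By \eqref{det},
\begin{equation}\label{diff}
(D_{v_1}+D_{v_2})\,\delta D=\tfrac z2\,\delta(BB^*).
\end{equation}
Hence $|\delta D|\lesssim\beta$ on $\Gamma_n$ for $|n|>N_1$, and on $|z+m|=N_1+\frac12$. The same bound holds inside these curves.

Now let $v_1,v_2\to v_0$. Since $D_{v_0}(\xi_n)=0$, \eqref{rel} shows that $\sup_n|D_{v_i}(\xi_n)|/\gamma_n\to0$. The numbers $B_{v_1}(\xi_n)$ and $B_{v_2}(\xi_n)$ have the same argument. So \eqref{diff} and \eqref{rel} give $|n|^{1/2}|\delta B(\xi_n)|=o(1)\beta$, uniformly in $n$. Next divide \eqref{diff} by $z^2$ and reduce it modulo $d$. This gives $|\mathcal L\delta b|=o(1)\beta$. The chosen functionals vanish on $\delta b$, so $|\delta b|=o(1)\beta$. Thus $\beta=0$ near $v_0$, and $A_{v_1}(0,\cdot)=A_{v_2}(0,\cdot)$.

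The equation $\partial_tA=[\mathbf V_n,A]$ is a closed, locally Lipschitz equation for the restriction of $A(0,\cdot)$ to a large disc. The equality therefore persists under $\Theta$. By Proposition \ref{flow}, $\Theta$ contains the translations. So $A_{v_1}(x,\cdot)=A_{v_2}(x,\cdot)$ for all $x$, and $v_1=v_2$ by \eqref{ode}.
\end{proof}

\subsection{The orbits are open}
Let $J(v)$ be the matrix with entries $J_{nk}=\mathbf X_k\phi_n(v)$.

\begin{lemma}\label{J}
The map $v\mapsto J(v)$ is norm continuous into the operators on $\ell^\infty$, and
\begin{equation}\label{tail}
\lim_{K\to\infty}\ \sup_{v\in\cI}\ \sup_n\sum_{|k|>K}|J_{nk}(v)-\delta_{nk}|=0 .
\end{equation}
The operator $J(v_0)$ is invertible.
\end{lemma}

\begin{proof}
We have $\mathbf X_kB=2(\mathbf V_k)_{11}B-2(\mathbf V_k)_{12}D$. For $|n|>N_1$, \eqref{Vest} and \eqref{rel} give
\[
|J_{nk}-\delta_{nk}|\lesssim\frac{\eps_k^2}{|k|}+\frac{\eps_k^2}{\langle n-k\rangle}+\frac{\eps_n\eps_k|n|^{1/2}}{|k|^{1/2}\langle n-k\rangle}.
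\]
By \eqref{sum}, the sum of this over $|k|>K$ is $O(\eps_K)$. The finitely many other rows are $O(\eps_k^2/|k|)$. This proves \eqref{tail}. For fixed $k$, the values $(\mathbf V_k)_{11}(\xi_n)$ are equicontinuous in $v$, and the term containing $D/B$ tends to zero uniformly as $|n|\to\infty$. Hence each column is continuous in $\ell^\infty$, and $J$ is norm continuous.

By \eqref{tail}, $J(v_0)-I$ is compact. It remains to show that $J(v_0)\theta=0$ implies $\theta=0$. Let $\cV=\sum\theta_k\mathbf V_k$ at $v_0$, and $\delta A=[\cV,A]$. Linearizing \eqref{det} gives $\Re(\delta B/B)(\xi_n)=0$ and $\mathcal L\delta b=0$. Together with $J(v_0)\theta=0$, this shows that $\delta B/D_{v_0}$ is entire. It tends to zero on large circles by \eqref{Bbound} and \eqref{Vest}. So $\delta B=0$, and then $\delta A=0$.

It follows that $\cV=\alpha A$, with $\alpha$ holomorphic off the contours. By \eqref{jump}, the function $F=2iy\alpha$ on $\cE$ is admissible with constants $\theta_n$, where $\theta_0=0$. By \eqref{S} and \eqref{Vest}, $F=2i\cV_{11}/S_{11}$ is a constant plus $O(\eps(z))$. Proposition \ref{lin}(1) shows that all the $\theta_n$ are equal, so they vanish.
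\end{proof}

\begin{proof}[Proof of Theorem \ref{tori}]
For $v_1$ near $v_0$, consider $\theta\mapsto\phi(\Theta(\theta)v_1)-\phi(v_1)$ on a small ball in $\ell^\infty$, with the angles lifted to $\R$. Its derivative is $J(\Theta(\theta)v_1)$, which is uniformly close to $J(v_0)$. By the inverse function theorem the map is injective, and its image contains a ball whose radius does not depend on $v_1$.

Let $v\to v_0$ in $\cI$. Choose $K\to\infty$ so slowly that $\max_{|n|\le K}|\phi_n(v)-\phi_n(v_0)|\to0$. For $|n|>K$ let $\theta_n^0\in[-\pi,\pi]$ represent $\phi_n(v)-\phi_n(v_0)$, and let $\theta_n^0=0$ otherwise. Then $v_1=\Theta(\theta^0)v_0$ tends to $v_0$. By \eqref{tail}, $\sup_n|\phi_n(v_1)-\phi_n(v)|\to0$. So there is a small $\theta$ with $\phi(\Theta(\theta)v_1)=\phi(v)$, and Lemma \ref{inj} gives $v=\Theta(\theta)v_1$.

Thus every orbit is open in the compact set $\cI$. There are finitely many orbits, and they are its connected components. Since $\cI$ is a union of components of $\Iso(u)$, the orbit of $u$ is $\cK(u)$.

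Finally, suppose that $\theta\in[-\pi,\pi]^{\Z\setminus\{0\}}$ fixes $v_0$ and is near $0$ in the product topology. By \eqref{tail}, $\|\theta\|_{\ell^\infty}$ is small. The injectivity above gives $\theta=0$. So the stabilizer is discrete, and hence finite.
\end{proof}

\section{Nondegeneracy of the frequencies}

\begin{theorem}\label{nondeg}
Let $u\in\cU$ be simple, with $u\notin H^{1/2}$. Let $(k_n)_{n\in\Z}$ be a nonzero, finitely supported real sequence with $\sum k_n=0$. Then the differential of $\sum k_n\eta_n$ at $u$ is not a multiple of the differential of the mass.
\end{theorem}

\begin{proof}
\emph{Step 1: the differential $\Omega\,dz$.} On $\cD_n$, let $g_n$ be a primitive of $\sum_{j\ne n}k_j/r_j$ that vanishes at some point of $\cD_n$. Since $\sum k_j=0$, we have $g_n'=O(\langle n\rangle^{-2})$. Let $\tilde G$ be given by Proposition \ref{lin} for these data, and put
\[
\Omega=\sum_j\frac{k_j}{r_j}+\tilde G' .
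\]
In $\cD_n$, $\Omega-k_n/r_n$ is the derivative of $y$ times a holomorphic function. Therefore
\begin{equation}\label{Om}
\psi=y\Omega\text{ is entire},\qquad\frac1{2\pi i}\oint_{\Gamma_n}\Omega\,dz=k_n,\qquad \Omega=O(\langle z\rangle^{-2})\text{ on }\cE .
\end{equation}

\emph{Step 2: variation of the constants.} We have $\delta p=\delta\Delta/(i\pi y)$ and $\delta y=\Delta\,\delta\Delta/y$. Vary $u$ in \eqref{G} and multiply by $\Omega$. On $\Gamma_n$ we obtain
\begin{equation}\label{dG}
\Omega\,\delta G+f_n\,\delta\Delta-\Omega\,\delta\eta_n=\psi\,\delta R_n,\qquad
f_n=\Big(\frac{2(p-p_n)}{i\pi}-R_n\Delta\Big)\frac\Omega y=O(\langle n\rangle^{-2}).
\end{equation}
Differentiating \eqref{G} in $z$ instead gives
\begin{equation}\label{dz}
\Omega G'+f_n\Delta'=\psi R_n' .
\end{equation}
Integrate \eqref{dG} over $\Gamma_n$ and sum. The right side is holomorphic in $\cD_n$ and contributes nothing. The function $\delta G$ is bounded by analyticity, so the integral of $\Omega\,\delta G$ over a large circle tends to zero. Hence
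\[
\sum_nk_n\,\delta\eta_n=\sum_n\frac1{2\pi i}\oint_{\Gamma_n}f_n\,\delta\Delta\,dz .
\]

Suppose, for a contradiction, that this is a multiple of $\delta m$. By \eqref{var} there is a constant $c$ with
\begin{equation}\label{vanish}
\sum_n\frac1{2\pi i}\oint_{\Gamma_n}f_n(w)\,w\,B(x,w)\,dw=c\,u(x),
\end{equation}
and the same holds with $B^*$ and $\bar u$. On $\Gamma_n$, \eqref{Bbound} and \eqref{ode} give $\|B\|_{L^2}\lesssim\langle n\rangle^{-1/2}\eps_n$ and $\|B\|_{H^1}\lesssim\langle n\rangle^{1/2}\eps_n$. So $\|B\|_{H^{1/2}}\lesssim\eps_n$, and the series converges in $H^{1/2}$. Since $u\notin H^{1/2}$, we must have $c=0$.

\emph{Step 3: $\psi$ vanishes at the distant critical points.} At $x=0$ set
\[
\cV(z)=\sum_n\frac1{2\pi i}\oint_{\Gamma_n}f_n(w)\,w\,V_w(z)\,dw .
\]
The series \eqref{vanish} and its companion converge to zero uniformly in $x$. Insert the $x$-derivatives of their partial sums into \eqref{var} and integrate by parts. The resulting variations of $M(0,z)$ tend to zero, so \eqref{laxt} gives $[\cV,A]=0$. Thus $\cV=\alpha A$, where $\alpha$ is holomorphic off the contours and
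\[
\alpha^{\rm in}-\alpha^{\rm out}=z^2f_n\qquad\text{on }\Gamma_n .
\]
We have $\cV(0)=0$ by \eqref{vanish}, so $\alpha(0)=0$. Define
\[
Q=\Delta'\alpha-z^2\Omega G'\ \text{ on }\cE,\qquad Q=\Delta'\alpha-z^2\psi R_n'\ \text{ on }\cD_n .
\]
By \eqref{dz} the two formulas agree on $\Gamma_n$, so $Q$ is entire. On a large circle, $\Delta'/D$ and $z^2\Omega G'$ are bounded, and
\[
|\alpha D|=|\cV_{11}|\lesssim\sum_n\frac{|z|}{\langle n\rangle\langle z-n\rangle}\lesssim\log|z| .
\]
Hence $Q$ is constant, and $Q=Q(0)=0$. In particular $\psi(\tau_n)R_n'(\tau_n)=0$, where $\tau_n$ is the zero of $\Delta'$ in $\cD_n$ and $|n|$ is large.

Dividing \eqref{G} by $r_n$ and integrating over $\Gamma_n$ shows that $\eta_n\to0$. So, with $s=z+m-n$,
\[
R_n=\frac{(-1)^ns^2}{i\sin\pi s}+o(1)
\]
on $\Gamma_n$, and hence in $\cD_n$. Therefore $|R_n'(\tau_n)|\to1/\pi$, and $\psi(\tau_n)=0$ for all large $|n|$.

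\emph{Step 4: the distant periods.} By Step 3, $q=\Omega/p'=i\pi\psi/\Delta'$ has finitely many poles. It is $O(|z|^{-2})$ on large circles, so it is a rational function that vanishes at infinity. It is not zero, since some $k_n\ne0$. Thus $q'\sim c_0z^{-l}$ at infinity, for some $c_0\ne0$ and $l>0$.

For large $|n|$, \eqref{Om} gives
\[
0=2\pi ik_n=\oint_{\Gamma_n}q\,dp=-\oint_{\Gamma_n}H_nr_n\,dz,\qquad H_n=q'\,\frac{p-n}{r_n}.
\]
The function $H_n$ is holomorphic in $\cD_n$. It equals $c_0n^{-l}(1+o(1))$ on $\Gamma_n$, and hence inside. Write $\zeta_n^\pm=a\pm b$, and collapse the contour onto the segment between these points. The last integral becomes
\[
\pm2ib^2\int_{-1}^1H_n(a+bt)\sqrt{1-t^2}\,dt .
\]
Since $u$ is simple, $b\ne0$. So this is not zero for large $|n|$, which is a contradiction.
\end{proof}

\section{Proof of the ergodic decomposition}

\begin{proof}[Proof of Theorem \ref{A}]
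As $\cX$ is separable, its simple points are covered by countably many neighborhoods $\cU$. Fix one of them, and a nonzero finitely supported integer sequence $(k_n)_{n\ne0}$. Put $k_0=-\sum_{n\ne0}k_n$. By \eqref{omega}, on $\cU\cap\cS_m$ the analytic function $\sum_{n\ne0}k_n\omega_n$ differs from $-\sum_nk_n\eta_n$ by a constant.

By Lemma \ref{null} and Proposition \ref{simple}, each nonempty open subset of $\cU\cap\cS_m$ contains a simple point that is not in $H^{1/2}$. By Theorem \ref{nondeg}, the zero set of $\sum k_n\omega_n$ therefore has empty interior. It is $\mu_m$-null by Lemma \ref{null}. There are countably many choices of $\cU$ and $k$. So $\mu_m$-almost every $u$ is simple and has rationally independent frequencies.

Fix such a $u$. Part (1) is Proposition \ref{flow}, which also gives $u(t)=\Theta(t\omega)u$. By the Kronecker--Weyl theorem, $t\omega$ is dense and equidistributed in $\T^\infty$. By Theorem \ref{tori}, $\cK(u)$ is the quotient of $\T^\infty$ by a finite subgroup. The dual of this quotient has finite index in a free abelian group of countably infinite rank. It is thus free of the same rank, and the quotient is isomorphic to $\T^\infty$. This proves (2) and (3).
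\end{proof}

\begin{proof}[Proof of Theorem \ref{Bthm}]
The exceptional set in the preceding proof is a Borel set that is null for every $\mu_m$. It is therefore null for $\mu$ and for $\nu$. Let $u$ lie outside it, with $m(u)<2$. By Theorem \ref{A}(1) and the continuity of $\Phi_t$, we have $u(t)=\Phi_tu$. So $\Phi_t$ and $\Theta(t\omega)$ agree on the trajectory of $u$, and by density on all of $\cK(u)$. Thus $\Phi_t$ acts on $\cK(u)$ as a minimal translation flow. It has pure point spectrum and entropy zero, and $\sigma_u$ is its only invariant probability measure. In particular $\sigma_u$ is ergodic and depends only on the set $\cK(u)$.

Let $\mathcal F$ be the $\sigma$-algebra of invariant sets. By Birkhoff's theorem and Theorem \ref{A}(3),
\[
\mathbb E_\nu[F\mid\mathcal F](u)=\int F\,d\sigma_u\qquad\nu\text{-almost surely}
\]
for every bounded continuous $F$, and hence for every bounded Borel $F$. So the $\sigma_u$ are the ergodic components of $\nu$, and $\nu$ has entropy zero. A bounded conserved $F$ agrees almost surely with $\int F\,d\sigma_u$, which is a function of $\cK(u)$. The unbounded case follows by truncation. The converse holds because each $\cK(u)$ is invariant.

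Finally, by Proposition \ref{asym}, each point of $\Iso(u)\cap\cX$ belongs to the set $\cI$ formed with some large $N$. By Theorem \ref{tori}, each of these sets is a finite union of tori. So $\Iso(u)$ contains at most countably many of the ergodic components.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} H. Bahouri and G. Perelman, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation with periodic boundary condition}, Int. Math. Res. Not. (2024); see also arXiv:2609.10005.

\bibitem{BK} R. F. Bikbaev and S. B. Kuksin, \emph{On the parametrization of finite-gap solutions by frequency and wavenumber vectors and a theorem of I. Krichever}, Lett. Math. Phys. 28 (1993).

\bibitem{B} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).

\bibitem{Br} J. T. Brereton, \emph{Invariant measure construction at a fixed mass}, arXiv:1802.00902.

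\bibitem{BTT} N. Burq, L. Thomann and N. Tzvetkov, \emph{Remarks on the Gibbs measures for nonlinear dispersive equations}, Ann. Fac. Sci. Toulouse Math. 27 (2018).

\bibitem{FM} H. Flaschka and D. W. McLaughlin, \emph{Canonically conjugate variables for the Korteweg--de Vries equation and the Toda lattice with periodic boundary conditions}, Progr. Theoret. Phys. 55 (1976).

\bibitem{GK} B. Gr\'ebert and T. Kappeler, \emph{The Defocusing NLS Equation and Its Normal Form}, European Mathematical Society, 2014.

\bibitem{GH} A. Gr\"unrock and S. Herr, \emph{Low regularity local well-posedness of the derivative nonlinear Schr\"odinger equation with periodic initial data}, SIAM J. Math. Anal. 39 (2008).

\bibitem{H} S. Herr, \emph{On the Cauchy problem for the derivative nonlinear Schr\"odinger equation with periodic boundary condition}, Int. Math. Res. Not. (2006).

\bibitem{KLT} T. Kappeler, P. Lohrmann and P. Topalov, \emph{On normalized differentials on families of curves of infinite genus}, Contemp. Math. 535 (2011).

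\bibitem{KT} T. Kappeler and P. Topalov, \emph{Arnold--Liouville theorem for integrable PDEs: a case study of the focusing NLS equation}, SIAM J. Math. Anal. 54 (2022).

\bibitem{KN} D. J. Kaup and A. C. Newell, \emph{An exact solution for a derivative nonlinear Schr\"odinger equation}, J. Math. Phys. 19 (1978).

\bibitem{KNV} R. Killip, M. Ntekoume and M. Vi\c san, \emph{On the well-posedness problem for the derivative nonlinear Schr\"odinger equation}, Anal. PDE 16 (2023); arXiv:2101.12274.

\bibitem{LRS} J. L. Lebowitz, H. A. Rose and E. R. Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Stat. Phys. 50 (1988).

\bibitem{MT} H. P. McKean and E. Trubowitz, \emph{Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points}, Comm. Pure Appl. Math. 29 (1976).

\bibitem{MV} H. P. McKean and K. L. Vaninsky, \emph{Cubic Schr\"odinger: the petit canonical ensemble in action-angle variables}, Comm. Pure Appl. Math. 50 (1997).

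\bibitem{NORS} A. Nahmod, T. Oh, L. Rey-Bellet and G. Staffilani, \emph{Invariant weighted Wiener measures and almost sure global well-posedness for the periodic derivative NLS}, J. Eur. Math. Soc. 14 (2012).

\bibitem{NRSS} A. Nahmod, L. Rey-Bellet, S. Sheffield and G. Staffilani, \emph{Absolute continuity of Brownian bridges under certain gauge transformations}, Math. Res. Lett. 18 (2011).

\bibitem{OQ} T. Oh and J. Quastel, \emph{On invariant Gibbs measures conditioned on mass and momentum}, J. Math. Soc. Japan 65 (2013).

\bibitem{RS} A. G. Reyman and M. A. Semenov-Tian-Shansky, \emph{Reduction of Hamiltonian systems, affine Lie algebras and Lax equations}, Invent. Math. 54 (1979).

\bibitem{TT} L. Thomann and N. Tzvetkov, \emph{Gibbs measure for the periodic derivative nonlinear Schr\"odinger equation}, Nonlinearity 23 (2010).

\end{thebibliography}

\end{document}
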